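# Zero-Order Nonsmooth Convex Stochastic Optimization in $d^{19/7}/\epsilon^2$ Evaluations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider minimizing a bounded convex function over a convex body in $\mathbb R^d$ when each function evaluation carries its own noise. The best known algorithms find an $\epsilon$-minimizer with $\tilde O(d^3/\epsilon^2)$ evaluations, and Bubeck, Eldan and Lee conjectured that this is optimal. We disprove the conjecture with an algorithm that uses $\tilde O(d^{19/7}/\epsilon^2+d^{O(1)})$ evaluations and assumes no smoothness, Lipschitz continuity or symmetry. The known lower bound is $\Omega(d^{5/2}/\epsilon^2)$, so this removes four sevenths of the gap in the exponent. The algorithm learns the geometry of the objective only at a coarse accuracy. It then uses cheap, coarse evaluations to track the Steiner point of the set of possible minimizers, which lets it finish with polynomially fewer accurate gradients than acceleration alone would use.

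## 1 Introduction

Let $\mathcal K\subset\mathbb R^d$ be a known convex body and $f:\mathcal K\to[0,1]$ an unknown convex function. An algorithm chooses points $x\in\mathcal K$ and observes $f(x)+\xi$, with fresh noise $\xi$ each time. How many evaluations does it need in order to find an $\epsilon$-minimizer?

When one noise sample can be evaluated at two points, the role of the dimension is understood. Kornowski and Shamir (2024) showed that the dependence on $d$ is then linear, as for smooth objectives, even when the goal is a stationary point of a nonconvex function. Their estimator subtracts two values that share their noise, so it works with arbitrarily small probes. With independent noise, small probes carry almost no signal, while large probes are useful only if they fit the unknown sublevel sets of $f$. In this model the dimension-dependence is open already for convex functions.

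Polynomial bounds were given by Agarwal et al. (2013) and Belloni et al. (2015), and $\Omega(d^2/\epsilon^2)$ evaluations are necessary even for smooth, strongly convex objectives (Shamir, 2013). Bubeck, Eldan and Lee (2016) conjectured that the optimal complexity is of order $d^3/\epsilon^2$. The upper half of the conjecture is now known. It follows from the $\tilde O(d^{3/2}\sqrt n)$ regret bounds of Lattimore and György (2023), Fokkema et al. (2024) and Lattimore (2024), and Bakhtiari et al. (2026) recently obtained this rate even for adversarial losses. In the other direction, Rajaraman and Han (2026) raised the lower bound to $\Omega(d^{5/2}/\epsilon^2)$ for $\epsilon=O(d^{-1/4})$.

We show that the lower half of the conjecture is false. For every convex body and every bounded convex function, $\tilde O(d^{19/7}/\epsilon^2)$ evaluations suffice once $\epsilon$ is polynomially small in $d$.

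The result does not determine the optimal exponent, which now lies in $[5/2,\,19/7]$. It concerns only the number of evaluations. We make no claim about running time or cumulative regret.

## 2 Preliminaries

**Setting.** Given the past and the query, the noise has mean zero and is $1$-subgaussian. By adding dummy coordinates we assume that $d=b^7$, where $b\ge2$ is a power of two. We also assume $\epsilon\le d^{-2}$, which affects only the additive term in our bound.

**Notation.** Let $\ell=\log(d/\epsilon)$. The letter $C$ denotes absolute constants. Both $A\lesssim B$ and $A=\tilde O(B)$ mean $A\le C\ell^CB$. A quantity is *polynomial* if it is at most $(d\ell)^C$. We write $\mathbb B_R$ for the centered Euclidean ball of radius $R$, and $g,g'$ for independent standard Gaussian vectors.

A compact convex set $L$ has support function $\sigma_L$ and Gaussian width $w(L)=\mathbb E\sigma_L(g)$. We have $w(TL)\le\|T\|w(L)$ for every matrix $T$, and $L\subseteq\mathbb B_{3w(L)}$ if $0\in L$. A random vector $X$ is *dominated* by $Y$ if $\mathbb E\varphi(X)\le\mathbb E\varphi(Y)$ for all convex $\varphi$.

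**Log-concave measures.** We use four known facts. In the first three, $X$ has density proportional to $e^{-V}$, where $V$ is convex and may take the value $+\infty$.

- **(F1)** $\mathbb EV(X)\le\inf V+d$ (see Fradelizi et al., 2016).
- **(F2)** If $V$ is $\mu$-strongly convex, then $X-\mathbb EX$ is dominated by $g/\sqrt\mu$ (Hargé, 2004).
- **(F3)** Let $p$ be a gauge, that is, a finite, nonnegative, convex, positively homogeneous function. Then $\mathbb Ep(X-\mathbb EX)$ and $\mathbb Ep(\mathrm{Cov}(X)^{1/2}g)$ agree up to a factor $C\log d$ (Eldan and Lehec, 2014; Bizeul and Klartag, 2025).
- **(F4)** If $S$ is a smooth Lipschitz map with $\mathbb ES(g)=0$ and $\varphi$ is convex, then $\mathbb E\varphi(S(g))\le\mathbb E\varphi(\frac\pi2\nabla S(g)g')$ (Pisier, 1986).

**Positions.** Appendix A constructs a convex function $h:\mathbb R^d\to[0,\infty)$ with compact sublevel sets, vanishing at some point $x^*$, and a known map $\Pi:\mathbb R^d\to\mathcal K$. They satisfy
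$$h(\Pi x)=f(\Pi x)-f_0\le h(x)$$
for a constant $f_0\le\inf f+\epsilon/2$. It therefore suffices to find $x$ with $h(x)\le\epsilon/2$.

**Definition 1.** Let $\lambda\in[\epsilon,2]$ and $W\ge d$. A system of affine coordinates is a *$(\lambda,W)$-position* if, in these coordinates, $\mathbb Eh(g)\le\lambda$ and the set $L=\{h\le\lambda\}$ has $w(L)\le W$.

In a position, $0\in L\subseteq\mathbb B_{3W}$, and $h$ is $e^{C\ell}$-Lipschitz (Appendix A).

**Randomized smoothing.** In a position, for $s\in(0,\frac12]$, let $h_s(x)=\mathbb Eh((1-s)x+sg)$. Convexity gives
$$h((1-s)x)\le h_s(x)\le(1-s)h(x)+s\lambda.\tag{1}$$
We measure cost in *units* of $d^2/\lambda^2$ evaluations. The following lemma is proved in Appendix B.

**Lemma 2.** Fix a $(\lambda,W)$-position and $R\in\{4W,5W\}$. Let $V=(\beta/\lambda)h_s+q$ on $\mathbb B_R$, where $\beta\ge1$ and $q$ is known, smooth and $\mu$-strongly convex with $\mu\le1$. Suppose that $\beta$, $1/s$, $1/\mu$, $W$ and $\sup\|\nabla q\|$ are polynomial. Then one can sample from the density proportional to $e^{-V}$, to any inverse-polynomial total variation error, using
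$$\tilde O\big((\beta/sd)^2/\mu\big)\ \text{units}$$
plus a polynomial number of evaluations.

We draw only polynomially many samples. From now on we treat them as exact and omit the additive polynomial costs.

**Proximal samples.** Let $V$ be as in Lemma 2, with $q$ merely convex and $V=+\infty$ outside $\mathbb B_R$. For a polynomial parameter $\Lambda\ge1$ define
$$\widetilde V(m)=\inf_{\rho\text{ with mean }m}\big\{\mathbb E_\rho V+\mathrm{KL}(\rho\,\|\,N(m,\Lambda I))\big\},\qquad M(y)=\min_m\Big\{\widetilde V(m)+\frac{\|m-y\|^2}{2\Lambda}\Big\}.$$
We call $M$ the *$\Lambda$-envelope* of $V$. A *proximal sample* at $y$ is a draw from the density proportional to $\exp(-V(x)-\|x-y\|^2/2\Lambda)$. This is the restricted Gaussian oracle of Lee et al. (2021). Its mean is a proximal point, a fact that goes back to Gribonval (2011).

**Lemma 3.**

(a) $\widetilde V$ is closed and convex, and it is $\mu$-strongly convex if $V$ is. The map $V\mapsto\widetilde V$ is monotone and commutes with adding linear functions.

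(b) $V\le\widetilde V$ everywhere, and $\widetilde V\le V+Cd\ell$ on $\mathbb B_{R-1}$.

(c) $M(y)=-\log\mathbb Ee^{-V(y+\sqrt\Lambda g)}$ is convex and $1/\Lambda$-smooth. If $X$ is a proximal sample at $y$, then $\mathbb EX$ attains the minimum defining $M(y)$, and $\mathbb EV(X)\le M(y)$. Moreover, $(y-X)/\Lambda-\nabla M(y)$ is dominated by $g/\sqrt\Lambda$.

*Proof.* If $\rho$ has mean $m$, then
$$\mathrm{KL}(\rho\|N(m,\Lambda I))+\|m-y\|^2/2\Lambda=\mathrm{KL}(\rho\|N(y,\Lambda I)).$$
By the Gibbs variational principle, $\widetilde V+\|\cdot\|^2/2\Lambda$ is therefore the conjugate of $\theta\mapsto\log\mathbb E\exp(\langle\theta,\sqrt\Lambda g\rangle-V(\sqrt\Lambda g))$. The Hessian of the latter function is a covariance matrix, which is at most $(\mu+1/\Lambda)^{-1}I$ by (F2). This gives the convexity claims, and the rest of (a) is immediate. The same principle shows that the law of $X$ is the optimal $\rho$ for $M(y)$. Together with (F2), this gives (c).

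The first inequality in (b) is Jensen's. For the second, take $\rho$ uniform on a ball of radius $e^{-C\ell}$ around $m$, on which $V$ varies by at most one. ∎

## 3 Algorithms and Main Results

We first explain where the exponent comes from. Finding a good position at accuracy $\lambda$ has cubic cost.

**Proposition 4.** Let $\lambda\in[\epsilon,1/d]$ be a power of two. With probability at least $0.9$, one can find a $(\lambda,W)$-position with $W=\tilde O(d)$ using $\tilde O(d)$ units, that is, $\tilde O(d^3/\lambda^2)$ evaluations.

We pay this cost only at a coarse accuracy $\lambda=K\epsilon$. The price is that probes at accuracy $\epsilon$ must be $K$ times smaller, so one accurate proximal sample costs $K^4$ units. The same trade-off appears in the analysis by Rajaraman and Han (2026) of their hard family. If $n$ accurate samples suffice, then balancing $nK^4=d$ gives the complexity $d^{5/2}\sqrt n/\epsilon^2$.

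After rescaling, the accurate samples are noisy gradients of a $1$-smooth envelope, which must be minimized to accuracy about $d$ over a set of radius about $d$. Gradient descent needs $n=d$ and recovers the cubic bound. Acceleration would give $n=\sqrt d$, but it accumulates noise. We prevent this by using coarse evaluations to keep the iterates in a set of small Gaussian width, as in Algorithm 1. This step combines gradient sliding (Lan, 2016) with the observation of d'Aspremont (2008) that gradient errors do not accumulate if they are uniformly small on the feasible set.

Acceleration alone thus leads to the exponent $11/4$, and $\sqrt d$ gradients are necessary over a Euclidean ball of this radius. To go further we use the width a second time. Each accurate gradient cuts away part of the set of possible minimizers. The Steiner point of a shrinking convex set travels a total distance of at most the Gaussian width, up to a logarithm (Bubeck et al., 2020; see Sellke, 2020, for a functional version). So if we could follow this point, the accelerated method would only need to search near it.

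Locating the Steiner point accurately enough is too expensive. Instead we estimate its *increments* from coarse evaluations and add them to the momentum variable, as in Algorithm 2. The estimation errors form a martingale, and the accelerated method pays only for their total variance. This gives $n=d^{3/7}$ and $K=b=d^{1/7}$.

**Theorem 5.** There is an absolute constant $C$ and a randomized algorithm with the following property. For every convex body $\mathcal K\subset\mathbb R^d$, every convex $f:\mathcal K\to[0,1]$ and every $\epsilon\in(0,1)$, it makes
$$\tilde O\left(\frac{d^{19/7}}{\epsilon^2}+d^C\right)$$
noisy evaluations in $\mathcal K$, and with probability at least $2/3$ returns $x\in\mathcal K$ with $f(x)\le\inf f+\epsilon$.

To state the algorithms, fix the position of Proposition 4 with $\lambda\in[b\epsilon,2b\epsilon)$. Define the coarse penalty
$$\Psi=(a/\lambda)h_{1/2},\qquad a=C\ell W.$$

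---

**Algorithm 1: Slide$(x,z)$.** The parameters are $\Lambda,\tau,t,\alpha,n$ and a gradient estimator for a function $M$. Put $\eta=\Lambda/\alpha$.

1. Set $x_1=x$ and $z_1=z$.
2. For $k=1,\dots,n$:
   - Set $y_k=(x_k+\alpha z_k)/(1+\alpha)$ and obtain an estimate $v_k$ of $\nabla M(y_k)$.
   - Let $H_k(z)=\langle v_k,z\rangle+\tau\Psi(z)+\|z-z_k\|^2/2\eta$. Draw $z_{k+1}$ from the density proportional to $e^{-H_k/t}$ on $\mathbb B_{5W}$.
   - Set $x_{k+1}=y_k+\alpha(z_{k+1}-z_k)$.
3. Return $x_{n+1}$, $z_{n+1}$ and the affine function $G(u)=\frac1n\sum_k\langle v_k,u-y_k\rangle$.

---

**Algorithm 2: Halve$(x_0,\gamma)$.** The input satisfies $h(x_0)\le\gamma$, with $\gamma\in[\epsilon/2,\lambda]$. The parameters $\varrho=\tilde O(d/b)$ and $\Gamma=\tilde O(d)$ are fixed in Section 4.

1. Put $s=\gamma/(200\lambda)$. Let $M$ be the $1$-envelope of $(\Gamma/\gamma)h_s$ on $\mathbb B_{4W}$. Estimate $\nabla M(y)$ by $y-X$, where $X$ is a proximal sample at $y$.
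2. Compute the initial point $z_0$ of Lemma 9.
3. For $j=1,\dots,J=1000b$:
   - Let $(x',z',G_j)=\mathrm{Slide}(x_{j-1},z_{j-1})$, with $\Lambda=\tau=t=1$, $\alpha=b^{-3}$ and $n=b^2$.
   - Record the cut $c_j=G_j+\Gamma/100$.
   - Compute two independent increment estimates $D_j,D_j'$ by Lemma 9.
   - If $\|D'_j\|\le\varrho$, *accept*: set $x_j=x'$ and $\bar z_j=(z_{j-1}+z')/2$. Otherwise *reject*: set $x_j=x_{j-1}$ and $\bar z_j=z_{j-1}$.
   - Let $z_j$ be the projection of $\bar z_j+D_j$ onto $\mathbb B_{4W}$.
4. Return the list of points $\Pi((1-s)X)$, over all proximal samples $X$ used to estimate $\nabla M$.

---

**High probability guarantee.** To reach failure probability $\delta$, run the whole algorithm $O(\log(1/\delta))$ times and compare the outputs by repeated evaluation. This multiplies the bound in Theorem 5 by a polylogarithmic factor in $1/\delta$.

## 4 Proof of Theorem 5

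We analyze Algorithm 1, construct the Steiner points and their increment estimates, and then combine them. Proposition 4 is proved in Section 5.

The penalty controls Gaussian noise through the convex function
$$\omega(v)=\sup_{x\in\mathbb B_{5W}}\big(\langle v,x\rangle-\Psi(x)\big)_+,\qquad\text{which satisfies}\qquad\mathbb E\,\omega(g)\le2a.\tag{2}$$
To see this, put $k=1+\Psi(x)/a$. By (1), $h(x/2)\le k\lambda$, so $x/2\in x^*+k(L-x^*)$. Hence $\langle v,x\rangle\le2k(\sigma_L(v)+\sigma_L(-v))$. Thus $\omega(v)\le a$ whenever $2(\sigma_L(v)+\sigma_L(-v))\le a$. Since $\sigma_L$ is $3W$-Lipschitz with Gaussian mean at most $W$, this condition fails at $v=g$ with probability at most $e^{-C\ell}$. On that event use $\omega(g)\le5W\|g\|$.

**Lemma 6.** Let $M$ be convex and $1/\Lambda$-smooth. Suppose that in Algorithm 1 each error $e_k=v_k-\nabla M(y_k)$ is dominated by $\tau g$, given the past. Suppose also that $\alpha\le1$, $\tau\le t$, $\eta t\ge1$, $x_1\in\mathbb B_{15W}$ and $z_1\in\mathbb B_{5W}$. Then all $x_k,y_k$ lie in $\mathbb B_{15W}$. There is a random variable $\mathcal E\ge0$ with $\mathbb E\mathcal E\lesssim td$ such that, simultaneously for all $u\in\mathbb B_{4W}$,
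$$\frac{M(x_{n+1})-M(x_1)}{n\alpha}\le G(u)+2t\Psi(u)+\frac{\|z_1-u\|^2-\|z_{n+1}-u\|^2}{2n\eta}+\mathcal E.$$
Each draw of $z_{k+1}$ costs $\tilde O(\tau^2\eta/t)$ units.

*Proof.* The cost follows from Lemma 2 with $\beta=\tau a/t$ and $\mu=1/(\eta t)$. The point $x_{k+1}$ is a convex combination of $x_k$ and $(1+\alpha)z_{k+1}-\alpha z_k$, which gives the norm bounds.

We have $x_{k+1}-x_k=\alpha(z_{k+1}-y_k)$. Smoothness and convexity at $y_k$ give
$$\begin{aligned}\frac{M(x_{k+1})-M(x_k)}{\alpha}&\le\langle\nabla M(y_k),z_{k+1}-y_k\rangle+\frac{\|z_{k+1}-z_k\|^2}{2\eta}\\&\le H_k(z_{k+1})-\langle v_k,y_k\rangle+\langle e_k,y_k\rangle+\tau\omega(-e_k/\tau).\end{aligned}$$

The point $z_{k+1}$ is a proximal sample at $z_k-\eta v_k$, for $V=\tau\Psi/t$ and parameter $\eta t$. Let $m_k$ be its conditional mean and $\nu_k=z_{k+1}-m_k$. By Lemma 3, $m_k$ minimizes the function obtained from $H_k$ by replacing $\tau\Psi$ with $t\widetilde V$. That function is $1/\eta$-strongly convex and at least $H_k$. Hence
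$$\min H_k\le\langle v_k,u\rangle+\tau\Psi(u)+Ctd\ell+\frac{\|u-z_k\|^2-\|u-m_k\|^2}{2\eta}.$$
Moreover,
$$-\|u-m_k\|^2=-\|u-z_{k+1}\|^2+\|\nu_k\|^2+2\langle\nu_k,m_k-u\rangle,$$
and $-\langle\nu_k,u\rangle/\eta\le t\Psi(u)+t\omega(-\nu_k/\eta t)$.

Averaging over $k$ proves the inequality, with $\mathcal E$ equal to the average of
$$\big(H_k(z_{k+1})-\min H_k\big)+Ctd\ell+\tau\omega\Big(\frac{-e_k}{\tau}\Big)+t\omega\Big(\frac{-\nu_k}{\eta t}\Big)+\frac{\|\nu_k\|^2}{2\eta}+|\langle e_k,y_k\rangle|+\frac{|\langle\nu_k,m_k\rangle|}{\eta}.$$
The first term has mean at most $td$ by (F1). By (F2), $\nu_k$ is dominated by $\sqrt{\eta t}\,g$. So by (2) the last five terms have means at most $2a\tau$, $2at$, $td/2$, $15W\tau$ and $5W\sqrt{t/\eta}$. Each of these is $\tilde O(td)$. ∎

**Steiner points.** Given the cuts $c_1,\dots,c_j$, define on $\mathbb B_{4W}$
$$V_j(x)=2\Psi(x)+\frac{\|x\|^2}{2d}+\log\Big(1+\sum_{i\le j}e^{c_i(x)}\Big).$$
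Form $\widetilde V_j$ with parameter $\Lambda=b^3$, and let $\phi_j$ be its convex conjugate. By Lemma 3, $\phi_j$ is $d$-smooth and $\phi_j\le\phi_{j-1}$. Put
$$Y_j(\theta)=\nabla\phi_j(\theta)=\arg\min_x\{\widetilde V_j(x)-\langle\theta,x\rangle\},\qquad u_j=\mathbb EY_j(g),\qquad\delta_j=\mathbb E[\phi_{j-1}(g)-\phi_j(g)].$$
The point $u_j\in\mathbb B_{4W}$ is our Steiner point. Call $j\in\{0,\dots,J\}$ *valid* if $c_i(x^*)\le a$ for all $i\le j$. In Lemmas 7–9 the cuts are held fixed.

**Lemma 7.** If $j$ is valid, then $V_j(u_j)\le\mathbb EV_j(Y_j(g))\lesssim d$ and $\sum_{i\le j}\delta_i\lesssim d$. For $j\ge1$,
$$\mathbb E\|Y_j(g)-Y_{j-1}(g)\|^2\le2d\,\delta_j,\qquad\|u_j-u_{j-1}\|\lesssim\delta_j+1.$$

*Proof.* Validity, (1) and Lemma 3(b) give $A:=\widetilde V_j(x^*)\lesssim d$. We have $\phi_j(g)\ge\langle g,x^*\rangle-A$ and $\phi_0\le\omega$, so $\sum_{i\le j}\delta_i\le A+2a$. Writing $Y=Y_j(g)$,
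$$\mathbb E\widetilde V_j(Y)=\mathbb E\langle g,Y\rangle-\mathbb E\phi_j(g)\le2a+\mathbb E\Psi(Y)+A.$$
Since $2\Psi\le V_j\le\widetilde V_j$, this gives $\mathbb EV_j(Y)\le4a+2A$. Jensen's inequality bounds $V_j(u_j)$.

Let $\psi=\phi_{j-1}-\phi_j\ge0$. As a $d$-smooth function minus a convex one, it satisfies
$$0\le\psi(\theta-d\nabla\psi(\theta))\le\psi(\theta)-\tfrac d2\|\nabla\psi(\theta)\|^2.$$
This proves the second-moment bound.

Gaussian integration by parts gives $u_{j-1}-u_j=\mathbb E[g\psi(g)]$. For a unit vector $v$ and $T\ge1$, splitting according to whether $\langle v,g\rangle\le T$ gives
$$\mathbb E[\langle v,g\rangle\psi(g)]\le T\delta_j+Ce^{-T^2/8}\big(\mathbb E\psi(g)^2\big)^{1/2}.$$
Since $\psi$ is $8W$-Lipschitz, $\mathbb E\psi(g)^2\le\delta_j^2+64W^2$. Take $T=C\sqrt\ell$. ∎

The points $Y_j(\theta)$ depend only on the recorded cuts and the coarse penalty. We compute them by a second use of Algorithm 1.

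**Lemma 8.** Let $B\in\{b,2b,\dots,b^2\}$ and let $\|\theta\|$ be polynomial. With $\tilde O(b^4B)$ units one can compute $\hat Y_j^B(\theta)\in\mathbb B_{4W}$ such that
$$\mathbb E\|\hat Y_j^B(\theta)-Y_j(\theta)\|^2\lesssim\frac dB\big(d+\Psi(Y_j(\theta))\big).$$

*Proof.* Let $M$ be the $b^3$-envelope of $V_j-\langle\theta,\cdot\rangle$. It is $1/(2d)$-strongly convex, with minimizer $Y=Y_j(\theta)$. Write $\mathrm{gap}(x)=M(x)-M(Y)$, so that $\|x-Y\|^2\le4d\,\mathrm{gap}(x)$.

Estimate each gradient by averaging $B/b$ proximal samples. This costs $\tilde O(b^2B)$ units, and the error is dominated by $\tau g$ with $\tau^2=1/(b^2B)$. Run Algorithm 1 with
$$\Lambda=b^3,\qquad t=1/B,\qquad\alpha=b^{-2},\qquad n=8b^2,\qquad\eta=b^5.$$
The condition $\tau\le t$ holds because $B\le b^2$. Each draw of $z_{k+1}$ costs $\tilde O(b^3)$ units, so one run costs $\tilde O(b^4B)$ units.

Start from $x\in\mathbb B_{15W}$, with $z$ its projection onto $\mathbb B_{4W}$. Let $\bar y$ be the average of the $y_k$. The errors have mean zero, so convexity gives $\mathbb EG(Y)\le-\mathbb E\,\mathrm{gap}(\bar y)$. Lemma 6 with $u=Y$ now gives
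$$\mathbb E\,\mathrm{gap}(\bar y)\le\frac{\mathrm{gap}(x)}8+\frac{\|x-Y\|^2}{16d}+2t\Psi(Y)+\tilde O(td)\le\frac38\mathrm{gap}(x)+\tilde O\big(t(d+\Psi(Y))\big).$$
By smoothness, $\mathrm{gap}(0)\le8W^2$. Start at $0$, restart from $\bar y$ a total of $C\ell$ times, and project the result onto $\mathbb B_{4W}$. ∎

We apply this lemma with $\theta=g$. The event that $\|g\|$ is not polynomial is absorbed into the total variation error of the sampler. Define
$$r_j=\mathbb E\,\hat Y_j^{b^2}(g)\in\mathbb B_{4W}.$$
We estimate $r_j-r_{j-1}$ using a common perturbation in both problems, as in variance-reduced methods (Fang et al., 2018), together with multilevel Monte Carlo (Giles, 2008; Asi et al., 2021).

**Lemma 9.** With $\tilde O(b^6)$ units one can compute $z_0\in\mathbb B_{4W}$ with $\mathbb E\|z_0-r_0\|^2\lesssim d^2/b$. For $j\ge1$, at the same cost, one can compute $D_j$ with $\mathbb ED_j=r_j-r_{j-1}$. If $j$ is valid, then
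$$\|r_j-u_j\|\lesssim\frac db,\qquad\kappa_j:=\mathbb E\|D_j-\mathbb ED_j\|^2\lesssim\frac{d\,\delta_j}b+\frac{d^2}{b^2}.$$
The first bound also holds for $j=0$.

*Proof.* For valid $j$, Lemmas 7 and 8 give $\mathbb E\|\hat Y_j^B(g)-Y_j(g)\|^2\lesssim d^2/B$. Taking $B=b^2$ bounds $\|r_j-u_j\|$. Let $z_0$ be the average of $b$ independent copies of $\hat Y_0^b(g)$. Its variance and its squared bias are both $\tilde O(d^2/b)$.

Put $Z^B=\hat Y_j^B(g)-\hat Y_{j-1}^B(g)$, with the same $g$ in all terms, and put $Z^{b/2}=0$. Let $D_j$ be the sum, over $B\in\{b,2b,\dots,b^2\}$, of the average of $b^2/B$ independent copies of $Z^B-Z^{B/2}$. The expectations telescope to $r_j-r_{j-1}$, and each level costs $\tilde O(b^6)$ units. By Lemma 7,
$$\mathbb E\|Z^b\|^2\lesssim d\,\delta_j+d^2/b,\qquad\mathbb E\|Z^B-Z^{B/2}\|^2\lesssim d^2/B\quad(B>b).$$
Dividing by the numbers of copies and summing gives the bound on $\kappa_j$. ∎

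**Lemma 10.** For suitable $\varrho=\tilde O(d/b)$ and $\Gamma=\tilde O(d)$, Algorithm 2 costs $\tilde O(d)$ units. With probability at least $1/2$, its list contains a point $x$ with $h(x)\le\gamma/4$.

*Proof.* Since $\lambda/\gamma\le4b$, a proximal sample for $M$ costs $\tilde O(b^4)$ units. Each of the $J$ iterations uses $b^2$ such samples, $b^2$ draws of cost $\tilde O(b^3)$, and two increment estimates. The total is $\tilde O(b^7)=\tilde O(d)$.

In the rest of the proof, hidden factors do not depend on $\Gamma$. We have $M\ge0$. If $\Gamma/(d\ell)$ is large enough, then (1) and Lemma 3(b) give
$$M(x^*)\le\Gamma/100,\qquad M(x_0)\le2\Gamma.$$
Let $N$ be the largest valid index. We will show that $\mathbb EN\le202b$. The event $\{j\le N\}$ is determined before $D_j$ and $D_j'$ are drawn. By Lemmas 7 and 9, always
$$\sum_{j\le N}\kappa_j\lesssim d^2/b,\qquad\sum_{j\le N}\|r_j-r_{j-1}\|\lesssim d.\tag{3}$$

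*Rejected iterations.* By (3) and the Cauchy–Schwarz inequality,
$$\mathbb E\sum_{j\le N}\|D_j'\|\le\mathbb E\sum_{j\le N}\big(\|r_j-r_{j-1}\|+\sqrt{\kappa_j}\big)\lesssim d.$$
So we can fix $\varrho=\tilde O(d/b)$ such that the expected number of rejected $j\le N$ is at most $b$.

*Accepted iterations.* For any points $z,z',u,r$, with $\bar z=(z+z')/2$,
$$\begin{aligned}\|z-u\|^2-\|z'-u\|^2&=2\|z-r\|^2-2\|\bar z-r\|^2-\tfrac12\|z'-z\|^2+2\langle z'-z,u-r\rangle\\&\le2\|z-r\|^2-2\|\bar z-r\|^2+2\|u-r\|^2.\end{aligned}$$
Let $j\le N$ be accepted. Lemma 6 holds for all $u$ simultaneously, so we may take $u=u_j$, although this point depends on the run. The definition of $V_j$ gives $G_j(u_j)+2\Psi(u_j)\le V_j(u_j)-\Gamma/100$. Using the last display with $r=r_{j-1}$, we obtain
$$\frac{\Gamma}{100}\le b\big(M(x_{j-1})-M(x_j)\big)+\frac{\|z_{j-1}-r_{j-1}\|^2-\|\bar z_j-r_{j-1}\|^2}{b^5}+\frac{\|u_j-r_{j-1}\|^2}{b^5}+V_j(u_j)+\mathcal E_j.\tag{4}$$

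We sum (4) over accepted $j\le N$ and take expectations. The first two terms vanish for rejected $j$, so they may be summed over all $j\le N$.

- The first term telescopes to at most $2b\Gamma$.
- Projection does not increase the distance to $r_j$, and $D_j$ is unbiased. So, conditionally on everything except $D_j$ up to iteration $j$,
 $$\mathbb E\|z_j-r_j\|^2\le\|\bar z_j-r_{j-1}\|^2+\kappa_j.$$
 The second term therefore contributes at most $b^{-5}\,\mathbb E\big[\|z_0-r_0\|^2+\sum_{j\le N}\kappa_j\big]\lesssim d^2/b^6=bd$.
- For accepted $j$, we have $\|u_j-r_{j-1}\|\le\|u_j-r_j\|+\|r_j-r_{j-1}-D_j'\|+\varrho$. By Lemma 9 and (3), the third term also contributes $\tilde O(bd)$.
- The last two terms contribute $\tilde O(bd)$ by Lemmas 6 and 7. Restricting to accepted iterations is harmless because $\mathcal E_j\ge0$.

Choose $\Gamma=\tilde O(d)$ large enough to dominate these hidden factors. Then the expected number of accepted $j\le N$ is at most $201b$. Hence $\mathbb EN\le202b$ and $\Pr[N=J]\le0.21$.

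*An invalid cut reveals a good point.* In every step of Slide, $\langle e_k,x^*-y_k\rangle$ is conditionally $18W$-subgaussian. With probability at least $0.99$, all these quantities are at most $a$. If also $N<J$, then some $c_j(x^*)>a$, so some step has $\langle\nabla M(y_k),x^*-y_k\rangle>-\Gamma/100$. By convexity, that step has $M(y_k)\le M(x^*)+\Gamma/100\le\Gamma/50$.

Consider the first step with $M(y_k)\le\Gamma/50$. By Lemma 3(c), its proximal sample has $\mathbb Eh_s(X)\le\gamma/50$. By (1) and Markov's inequality, the corresponding listed point has $h\le\gamma/4$, except with probability $0.08$. The total failure probability is at most $0.3$. ∎

We can now complete the proof of Theorem 5. Given $x_0$ with $h(x_0)\le\gamma$, run Algorithm 2 independently $C\ell$ times. Estimate $f$ to within $\gamma/8$ at each of the $\tilde O(b^3)$ listed points, and keep the point with the smallest estimate. The estimates take $\tilde O(b^3/\epsilon^2)$ evaluations. Except with probability $e^{-3\ell}$, the selected point has $h\le\gamma/2$.

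Start from $x_0=0$ and $\gamma=\lambda$. After at most $\log_2(4b)$ halvings we have $h\le\epsilon/2$. Including Proposition 4, the success probability is at least $2/3$ and the cost is $\tilde O(d)$ units. This is
$$\tilde O\Big(\frac{d^3}{\lambda^2}\Big)=\tilde O\Big(\frac{d^3}{b^2\epsilon^2}\Big)=\tilde O\Big(\frac{d^{19/7}}{\epsilon^2}\Big)$$
evaluations, in addition to the polynomial terms. ∎

## 5 Proof of Proposition 4

Positions with $W=\tilde O(d)$ exist by the estimates of Milman (2015) and Bizeul and Klartag (2025). Our task is to find one from noisy values. We use the following variant, for nonsymmetric sets, of Pisier's method for extracting the linear part of a Gaussian function.

**Lemma 11.** Let $S:\mathbb R^d\to\mathbb R^d$ be smooth, with $\mathbb ES(g)=0$ and a symmetric Jacobian of norm at most one. Put $T=\mathbb E\nabla S(g)$. For every compact convex $L$ and $\rho\in(0,\frac12]$,
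$$w(TL)\le\rho^{-1}\,\mathbb E\sigma_L(S(g))+C\rho\sqrt{\log d}\;w(L).$$

*Proof.* Write $P_\rho F(x)=\mathbb EF(\rho x+\sqrt{1-\rho^2}\,g)$, and let $E=T-P_\rho\nabla S$. Integration by parts gives
$$\partial_iE(x)=-\frac{\rho}{\sqrt{1-\rho^2}}\,\mathbb E\big[g_i\,\nabla S(\rho x+\sqrt{1-\rho^2}\,g)\big].$$
By Bessel's inequality, $\sum_i\|\partial_iE(x)v\|^2\le2\rho^2$ for every unit vector $v$. Since $\mathbb EE(g)=0$, (F4) and the bound for matrix Gaussian series (Tropp, 2012) give $\mathbb E\|E(g)\|\le C\rho\sqrt{\log d}$.

The map $R(x)=\rho Tx-P_\rho S(x)$ has Gaussian mean zero and Jacobian $\rho E$. By (F4),
$$\mathbb E\sigma_L(R(g))\le\tfrac\pi2\rho\,\mathbb E\|E(g)\|\,w(L).$$
Finally, $\rho\,w(TL)\le\mathbb E\sigma_L(P_\rho S(g))+\mathbb E\sigma_L(R(g))$. By Jensen's inequality the first term is at most $\mathbb E\sigma_L(S(g))$. ∎

We show how to pass from a $(\lambda,W)$-position to a $(\lambda/2,\,W/2+Cd\ell^3)$-position, using $\tilde O(W^2/d)$ units and with failure probability at most $1/(C\ell)$.

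**Construction.** Put $s=1/32$. Let $X$ have density proportional to $e^{-V}$ on $\mathbb B_{4W}$, where
$$V=\frac{200d}{\lambda}h_s+\frac{d}{2W^2}\|\cdot\|^2.$$
Let $\Lambda=C\ell^3$ and $Y=X+\sqrt\Lambda g$. Define
$$m=(1-s)\mathbb EX,\qquad Q=\mathbb E\,\mathrm{Cov}(X\mid Y)/\Lambda.$$
By (F2), $0\preceq Q\preceq I$. By the law of total variance, $\Lambda Q^2\preceq\Lambda Q\preceq\mathrm{Cov}(X)$.

Let $\hat m$ be the average of $C\ell^6$ independent copies of $(1-s)X$. To estimate $Q$, draw $C\ell$ copies of $Y$, and for each of them draw $C(d+\ell)$ samples of $X$ given $Y$. The latter are proximal samples, so they are $\sqrt\Lambda$-subgaussian. Average their empirical covariances, divide by $\Lambda$, and clip the eigenvalues to $[0,1]$. By the standard subgaussian covariance bound and the matrix Hoeffding inequality, the result satisfies $\|\hat Q-Q\|\le1/128$, except with probability $e^{-3\ell}$.

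A copy of $X$ costs $\tilde O(W^2/d)$ units and a proximal sample costs $\tilde O(1)$, so the cost is as claimed. The new coordinates are given by
$$x\mapsto\tfrac78\hat m+Ax,\qquad A=\tfrac1{16}I+8\hat Q.$$

**The Gaussian fits.** By (1), $V(x^*)\le11d$. So (F1) gives $\mathbb Eh((1-s)X)\le\lambda/16$, and hence $h(m)\le\lambda/16$. Let $p$ be the gauge of $\{h\le\lambda/8\}-m$. By convexity $p(x-m)\le1+16h(x)/\lambda$, so $\mathbb Ep((1-s)X-m)\le2$.

Averages of independent log-concave vectors are log-concave. The two directions of (F3) therefore give
$$\mathbb Ep(Qg)\le C\ell/\sqrt\Lambda,\qquad\mathbb Ep(\hat m-m)\le1/(C\ell).$$
By Markov's inequality we may assume that $p(\hat m-m)\le1/2$.

The Lipschitz constant of a gauge is at most three times its Gaussian mean. By Gaussian concentration and the choice of $\Lambda$, we thus have $p(\frac{64}7Qg)\le1/2$ except with probability $e^{-C\ell}$, with $C$ as large as we like. Using the Lipschitz bound for $h$ on the exceptional event, we obtain $\mathbb Eh(\hat m+\frac{64}7Qg)\le\lambda/4$. Now
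$$\tfrac78\hat m+Ag=\tfrac78\big(\hat m+\tfrac{64}7Qg\big)+\tfrac18\big(\tfrac12I+64(\hat Q-Q)\big)g.$$
The last matrix has norm at most one, so its product with $g$ is dominated by $g$. Hence $\mathbb Eh(\frac78\hat m+Ag)\le\lambda/4+\lambda/8\le\lambda/2$.

**The width contracts.** Let $M$ be the $\Lambda$-envelope of $V$. The density of $Y$ is proportional to $e^{-M}$, so $\mathbb E\nabla M(Y)=0$ and $\mathbb E\langle\nabla M(Y),Y\rangle=d$. We have $M\ge0$, and $M\le Cd\ell$ on $L$ by (1) and Lemma 3(b). Convexity gives
$$\mathbb E\sigma_L(\nabla M(Y))\le\sup_LM-\mathbb EM(Y)+d\le Cd\ell.$$
Also, $\Lambda\nabla^2M(y)=I-\mathrm{Cov}(X\mid Y=y)/\Lambda$. So Lemma 11 applies to $S(x)=\sqrt\Lambda\,\mathbb E\nabla M(X+\sqrt\Lambda x)$, with $T=I-Q$. Taking $\rho=1/(C\sqrt\ell)$ gives
$$w((I-Q)L)\le W/64+Cd\ell^3.$$

By convexity of $1/(\frac1{16}+8x)$ on $[0,1]$, we have $A^{-1}\preceq16(I-\hat Q)+\frac18I$. These matrices commute, so $A^{-1}$ is a contraction times the right-hand side. Therefore
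$$w(A^{-1}L)\le16\,w((I-Q)L)+\big(\tfrac{16}{128}+\tfrac18\big)W\le W/2+Cd\ell^3.$$
In the new coordinates, $\{h\le\lambda/2\}$ lies in a translate of $A^{-1}L$. This completes the step.

**Iteration.** Appendix A provides a $(2,W_0)$-position with $W_0=O(d^2\sqrt\ell)$. When the accuracy reaches $\lambda'$, the width bound is at most $\lambda'W_0+Cd\ell^3$. The next step therefore takes $\tilde O(dW_0^2+d^3/\lambda'^2)$ evaluations. Summing over the $O(\ell)$ steps gives the stated cost. For $\lambda\le1/d$ the final width is $\tilde O(d)$. ∎

## Appendix A: Extension of the Objective

We use the perspective extension of Fokkema et al. (2024) and Lattimore (2024). By John's theorem, assume $\mathbb B_1\subseteq\mathcal K\subseteq\mathbb B_d$. Let $\zeta=e^{-C\ell}$ with $C$ large. Let $\chi(x)$ be the maximum of $1$ and the gauge of $(1-\zeta)\mathcal K$ at $x$. Define
$$\Pi x=x/\chi(x),\qquad f_0=\min_{(1-\zeta)\mathcal K}f,\qquad h(x)=\chi(x)f(\Pi x)+\frac{\chi(x)-1}\zeta-f_0.$$
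Convexity gives $f_0\le\inf f+\zeta$. Directly from the definition,
$$h(x)\ge f(\Pi x)-f_0=h(\Pi x)\ge0,\qquad h(x)\ge(\chi(x)-1)/\zeta.$$

To check that $h$ is convex, note that $t\mapsto tf(x/t)$ is convex for $t\ge(1-\zeta)\chi(x)$ and takes values in $[0,t]$. Its slope on $[\chi(x),\infty)$ is therefore at least $-1/\zeta$. Hence
$$h(x)+f_0=\min_{t\ge\chi(x)}\{tf(x/t)+(t-1)/\zeta\},$$
which is a partial minimum of a jointly convex function. Since $h(x)\le(2+4\|x\|)/\zeta$, convexity also shows that $h$ is $4/\zeta$-Lipschitz.

Suppose that $x\mapsto c+Ax$ is a position. Then $\mathbb E\|c+Ag\|\le d\,\mathbb E\chi(c+Ag)\le2d$, so $\|A\|\le Cd$. In these coordinates $h$ is therefore $e^{C\ell}$-Lipschitz and $\chi$ is $Cd$-Lipschitz.

Finally, $h\le1$ on $\mathbb B_{1/2}$ and $\{h\le2\}\subseteq\mathbb B_{2d}$. Hence $x\mapsto x/(C\sqrt{d\ell})$ is a $(2,W_0)$-position with $W_0=O(d^2\sqrt\ell)$.

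## Appendix B: Proof of Lemma 2

We turn the evaluation noise into the Brownian motion of a Langevin diffusion. Write $F=(\beta/\lambda)h_s$, so that $F\ge0$ and $F(0)\le\beta$.

**Bounded responses.** Let $K=C\sqrt\ell$. Clip each response to $[-K,K]$ and round it randomly to $\pm K$, preserving its mean. The result is within total variation $e^{-C\ell}$ of a fresh $\pm K$ variable with mean exactly $f(x)$. By a union bound over all evaluations, we may assume that responses have this form.

**Gradients with Gaussian noise.** Fix $x$ with $F(x)$ polynomial, and put $w=(1-s)x+sg$. We have $\nabla h_s(x)=\frac{1-s}s\mathbb E[h(w)g]$. The contribution of $(\chi-1)/\zeta$ is known. The rest is $\frac{1-s}s\mathbb EZ$, where $Z=\chi(w)Yg$ and $Y$ is a response at $\Pi w$.

Since $\mathbb E(\chi(w)-1)\le\zeta h_s(x)$ and $\chi$ is $Cd$-Lipschitz, the choice of $\zeta$ gives
$$\mathbb E(\chi(w)-1)^8\le\big(\mathbb E(\chi(w)-1)\cdot\mathbb E(\chi(w)-1)^{15}\big)^{1/2}\le1.$$
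So for $v=CK^2$ we have $\Sigma:=\mathrm{Cov}(Z)\preceq vI$ and $\mathbb E\|Z\|^4\le Cv^2d^2$.

Take $2N$ independent copies of $Z$. Let $\bar Z$ be the mean of the first $N$. Let $\hat\Sigma$ be the empirical covariance of the others, with eigenvalues clipped to $[0,v]$. Add to $\bar Z$ a Gaussian vector with covariance $(2vI-\hat\Sigma)/N$.

Replacing $\hat\Sigma$ by $\Sigma$ changes the law of this sum by at most $C\,\mathbb E\|\hat\Sigma-\Sigma\|_F/v\le Cd/\sqrt N$ in total variation. The added Gaussian smooths any test function bounded by one into a function with third derivative at most $C(N/v)^{3/2}$. Replacing the summands of $\bar Z$ one at a time by Gaussians with the same mean and covariance therefore costs at most $Cd^{3/2}/\sqrt N$. Thus the sum is within total variation $Cd^{3/2}/\sqrt N$ of $N(\mathbb EZ,2vI/N)$.

We may always add further Gaussian noise. Hence, for any $\delta>0$, we can produce $\nabla F(x)+\sqrt{2/\delta}\,g$ to any inverse-polynomial error using
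$$O\big(v\delta\beta^2/(\lambda s)^2\big)\tag{5}$$
evaluations plus a polynomial number.

**The diffusion.** Consider $dX_t=-\nabla V(X_t)\,dt+\sqrt2\,dB_t$, normally reflected in $\mathbb B_R$, with $X_0=0$. Its stationary density is proportional to $e^{-V}$. Under synchronous coupling, its distance to a stationary copy at time $t$ is at most $Re^{-\mu t}$. An extra drift of that magnitude toward the copy makes the two meet within one more time unit. By Girsanov's theorem and Pinsker's inequality, $X_T$ has the required accuracy for $T=C\ell/\mu$.

Next we show that $F$ stays polynomial along the path. Write the derivatives of $h_s$ by Gaussian integration by parts and split at $\|g\|^2=C(d+\ell)$. On the tail use $h(w)\le h_s(x)+e^{C\ell}\|g\|$. This gives a polynomial $P\ge\beta$ such that
$$\|\nabla F\|,\ \|\nabla^2F\|\le P(1+F).$$

Let $\Xi(x)=F(x)+dP\|x\|^2$. Convexity gives $\langle x,\nabla F(x)\rangle\ge F(x)-\beta$. Hence reflection does not increase $\Xi$, and the drift of $\Xi(X_t)$ is at most
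$$\tfrac14\|\nabla q\|^2+dP(1+F)+2dP\big(\beta-F+R\|\nabla q\|+d\big),$$
which is bounded by a polynomial. By the maximal inequality, there is a polynomial $P'$ such that $X_t$ stays in the convex set $\{F\le P'\}$ up to time $T$, except with the required inverse-polynomial probability.

**Discretization.** Freeze $\nabla F$ at the start of each time interval of length $\delta$, leaving the known drift $\nabla q$ and the reflection unchanged. On $\{F\le P'\}$ the gradient and Hessian of $F$ are polynomial. By Itô's formula, the mean squared displacement of the stopped diffusion within an interval is at most a polynomial times $\delta$. By Girsanov's theorem, the Kullback–Leibler divergence between the two processes, both stopped on leaving $\{F\le P'\}$, is also at most a polynomial times $\delta$. So an inverse-polynomial $\delta$ suffices.

On an interval starting at $x$, the frozen process is a known function of the driving path $-t\nabla F(x)+\sqrt2B_t$. The endpoint of this path has the law of $-\delta(\nabla F(x)+\sqrt{2/\delta}\,g)$, which we can produce at the cost (5). Given the endpoint, the path is a Brownian bridge and needs no evaluations. Summing (5) over the $T/\delta$ intervals gives $\tilde O(\beta^2/(\lambda^2s^2\mu))$ evaluations plus a polynomial number, as claimed. ∎
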